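\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathscr D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\Osc}{\mathrm{Osc}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Car}{Car}

\begin{document}

\title[Truncated Toeplitz operators on arbitrary model spaces]{Schatten--Lorentz properties of truncated Toeplitz operators on arbitrary model spaces}
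\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a truncated Toeplitz operator on a model space $K_\Theta$ belongs to the Schatten--Lorentz class $S^{p,q}$, for every inner function $\Theta$, every symbol, and all $p\in(1,\infty)$ and $q\in(0,\infty]$. Its norm is comparable, with constants depending only on $p$ and $q$, to an explicit dyadic oscillation norm of the symbol with respect to two Clark measures. We deduce this from a two-sided estimate for singular integrals with arbitrary matrix weights, which also describes the Schatten--Lorentz norms of commutators for non-doubling measures and of functions of rank-one perturbations. The proof adapts the matrix-weighted nearly weakly orthogonal (NWO) sequences of Hyt\"onen and Quan, with a triangular factorisation of the averages of the weight in place of the $A_2$ condition.
\end{abstract}

\maketitle

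\section{Introduction}

Let $\Theta$ be a non-constant inner function in the unit disc, and let $P_\Theta$ be the orthogonal projection of $L^2(\T)$ onto the model space $K_\Theta:=H^2\ominus\Theta H^2$. The truncated Toeplitz operator with symbol $\varphi\in L^2(\T)$ is given by
\[
 A_\varphi f:=P_\Theta(\varphi f),\qquad f\in K_\Theta\cap H^\infty.
\]
Toeplitz matrices, Wiener--Hopf operators on an interval and functions of the compressed shift are all of this form. Sarason \cite{Sarason} made these operators the subject of a common theory, and showed that each of them has a symbol $\phi+\overline\psi$ with $\phi,\psi\in K_\Theta$.

A basic problem of this theory is to read off from the symbol how fast the singular values decay. For Hankel operators, Peller's theorem \cite{PellerBook} identifies the Schatten class $S^p$ with a Besov space. For truncated Toeplitz operators, answers have been found in special cases. Rochberg \cite{Rochberg}, Peller \cite{Peller88} and Bessonov \cite{BessonovPW} treated the Paley--Wiener space. Lopatto and Rochberg \cite{LR} settled the case of analytic or co-analytic symbols and the case $p=2$, and studied thin Blaschke products and some singular inner functions. When $\Theta$ is one-component, Baranov's embedding theorem \cite{Baranov} covers the operators generated by positive measures, and Bessonov \cite{Bessonov} formulated a conjecture for general symbols. See \cite{CFT} for a survey. We know of no published criterion, for any $p\neq2$, that applies to all inner functions and all symbols.

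In the Clark representation, a truncated Toeplitz operator becomes a commutator with the Cauchy transform; this connection appears in \cite{Bessonov,Rochberg}. The Schatten theory of commutators runs from Janson and Wolff \cite{JW} and Rochberg and Semmes \cite{RS} to recent work on metric spaces \cite{Hyto} and on matrix weights \cite{HQ,LLSW}. These papers assume doubling measures and $A_2$ weights, whereas a Clark measure can be any finite singular measure. The two-weight theory of \cite{LSSUW,LSWWW} admits such measures, but it addresses boundedness and compactness. Our aim is to fill this gap for $1<p<\infty$.

Let $\omega,\sigma$ be Radon measures on $\R^n$, let $b\in L^2_{\rm loc}(\omega+\sigma)$, and let $\kappa\in\R$. For a cube $Q$, let $\langle b\rangle^\omega_Q$ be the $\omega$-average of $b$ on $Q$, and put
\[
 \omega_b(Q):=\int_Q|b-\langle b\rangle_Q^\omega|^2\,d\omega,\qquad
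 \sigma_b(Q):=\int_Q|b-\langle b\rangle_Q^\sigma|^2\,d\sigma.
\]
To each Whitney pair $(Q,R)$ of dyadic cubes we attach three numbers,
\begin{equation}\label{three}
\begin{gathered}
 t^{11}_{QR}:=\frac{\sqrt{\omega(Q)\sigma(R)}}{\ell(Q)^\kappa}\,
 \big|\langle b\rangle_Q^\omega-\langle b\rangle_R^\sigma\big|,\\
 t^{21}_{QR}:=\frac{\sqrt{\omega_b(Q)\sigma(R)}}{\ell(Q)^\kappa},\qquad
 t^{12}_{QR}:=\frac{\sqrt{\omega(Q)\sigma_b(R)}}{\ell(Q)^\kappa}.
\end{gathered}
\end{equation}
Each sequence is summed in $\ell^2$ along chains of cubes on which one of the two set functions under its square root stays between consecutive powers of $2$. The $\ell^{p,q}$ norms of these sums make up $\|b\|_{\Osc^{p,q}_\kappa(\omega,\sigma)}$; see Definition~\ref{def:norm}. For $q=p>2$, Proposition~\ref{closed} gives a closed formula without chains.

We can now state the main theorem. We regard $\T$ as a subset of $\R^2$, and write $\sigma_\pm$ for the Clark measures of $\Theta$ at $\pm1$ (Subsection~\ref{sec:model}).

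\begin{theorem}\label{main}
Let $\Theta$ be a non-constant inner function, let $\phi,\psi\in K_\Theta$, and define
\[
 b:=\pm(\phi+\overline\psi)\qquad\sigma_\pm\text{-almost everywhere}.
\]
Let $p\in(1,\infty)$ and $q\in(0,\infty]$. Then $A_{\phi+\overline\psi}$ extends to an operator in $S^{p,q}(K_\Theta)$ if and only if $\|b\|_{\Osc_1^{p,q}(\sigma_+,\sigma_-)}<\infty$. In this case
\[
 \|A_{\phi+\overline\psi}\|_{S^{p,q}}\approx\|b\|_{\Osc_1^{p,q}(\sigma_+,\sigma_-)},
\]
with constants that depend only on $p$ and $q$.
\end{theorem}

Although Theorem~\ref{main} is a scalar statement, it rests on a theorem about matrix weights. The relevant weights are the Gram matrices of the functions $1$ and $b$, which have rank one at every point.

\begin{theorem}\label{matrix}
Let $\omega,\sigma$ be Radon measures on $\R^n$, and let $K$ be a non-degenerate kernel of order $\kappa$ (Definition~\ref{def:kernel}). Let $F\in L^2_{\rm loc}(\omega;\C^{d\times N})$, $G\in L^2_{\rm loc}(\sigma;\C^{d\times N})$ and $\Gamma\in\C^{N\times N}$. For $p\in(1,\infty)$ and $q\in(0,\infty]$, let $\Lambda^{p,q}$ be the quantity \eqref{Lambda}, which is computed from the integrals of $F^*F$ and $G^*G$ over dyadic cubes. Then
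\[
 \inf_T\|T\|_{S^{p,q}}\approx\Lambda^{p,q},
\]
where $T$ runs over the bounded operators from $L^2(\sigma;\C^d)$ to $L^2(\omega;\C^d)$ whose kernel off the diagonal is
\begin{equation}\label{fullkernel}
 K(x,y)\,F(x)\Gamma G(y)^*,
\end{equation}
and $\inf\varnothing=\infty$. The constants depend only on $n,N,p,q$ and $K$.
\end{theorem}

The kernels \eqref{fullkernel} include $K(x,y)V^{1/2}(x)(B(x)-B(y))U^{-1/2}(y)$, that is, commutators with a matrix symbol $B$ from $L^2(U)$ to $L^2(V)$. Only local square integrability of the factors is required. In exchange, we ask more of $K$ than \cite{HQ,LLSW} do, and we work on $\R^n$. For scalar symbols we obtain the following.

\begin{corollary}\label{cor:comm}
Let $\omega,\sigma,K,p,q$ be as in Theorem~\ref{matrix}.
\begin{enumerate}[\upshape(i)]
\item If $b\in L^2_{\rm loc}(\omega+\sigma)$, then $\inf_T\|T\|_{S^{p,q}}\approx\|b\|_{\Osc_\kappa^{p,q}(\omega,\sigma)}$, where $T$ runs over the bounded operators with kernel $(b(x)-b(y))K(x,y)$ off the diagonal.
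\item If $T_0:L^2(\sigma)\to L^2(\omega)$ is bounded with kernel $K$ off the diagonal, and $b$ is a bounded Borel function, then
\[
 \|[b,T_0]\|_{S^{p,q}}\approx\|b\|_{\Osc_\kappa^{p,q}(\omega,\sigma)}.
\]
\item Let $H_0$ be self-adjoint with a cyclic vector $e$, and let $H_1=H_0+e\otimes e$. Let $\sigma$ and $\omega$ be the spectral measures of $e$ for $H_0$ and $H_1$. Then, for every bounded Borel function $b$ on $\R$,
\[
 \|b(H_1)-b(H_0)\|_{S^{p,q}}\approx\|b\|_{\Osc_1^{p,q}(\omega,\sigma)}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Item (i) is Theorem~\ref{matrix} for the data of Example~\ref{ex:comm}. Item (ii) follows from (i) and Lemma~\ref{unique}(b). In (iii), the vector $e$ is also cyclic for $H_1$. In the two spectral representations, the identity becomes a unitary $T_0:L^2(\sigma)\to L^2(\omega)$, and $b(H_1)-b(H_0)$ becomes $[b,T_0]$. For a Whitney pair $(Q,R)$, the operator $Z=1_QT_01_R$ satisfies $xZ-Zy=1_Q\otimes1_R$. As $\overline Q$ and $\overline R$ are disjoint, this Sylvester equation has a unique bounded solution, namely the operator with kernel $1/(x-y)$ on $Q\times R$. Thus (ii) applies.
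\end{proof}

We do not treat $p\le1$. Example~\ref{ex:sharp} shows that Corollary~\ref{cor:comm} fails for $p=q=1$, and that the summation along chains cannot be omitted.

The method comes from Hyt\"onen and Quan \cite{HQ}. They absorb a matrix weight into the NWO sequences of \cite{RS}, normalise on each cube by the square root of the average of the weight, and apply the Carleson averaging argument of \cite{Hyto,RS}. The lower bound is then the dual of the same estimate. Their normalisation is controlled by the reverse H\"older inequality, which is not available here. We use the \emph{triangular} square root instead. This splits an arbitrary matrix weight into $N$ families of vectors, each having exactly the Gram matrix of a family of normalised indicator functions (Lemma~\ref{GS}).

Several other ingredients have precedents. Gram--Schmidt orthogonalisation on cubes underlies the weighted Alpert wavelets of \cite{RSW}. Cutting a chain where a measure doubles is customary in the spectral theory of Hardy operators; see \cite{AJPR}. Combining random signs with Schur multipliers, as in Proposition~\ref{synthesis}, is the Littlewood--Paley argument of \cite{CGPT}.

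Section~\ref{prelim} contains the definitions and the results that we quote. Section~\ref{NWO} proves the NWO estimates. The two halves of Theorem~\ref{matrix} are derived in Sections~\ref{lower} and~\ref{upper}, and Section~\ref{TTO} completes the proof of Theorem~\ref{main}.

\section{Preliminaries}\label{prelim}

Implicit constants may depend on dimensions $n,N$, on exponents and on the constants of the kernels, but never on the measures or weights. We write $u\otimes v$ for the operator $h\mapsto\langle h,v\rangle u$.

\subsection{Dyadic cubes and layers}

Let $\D=\bigcup_k\D_k$ be the standard half-open dyadic cubes of $\R^n$, with side length $\ell(Q)=2^{-k}$ for $Q\in\D_k$. Two cubes of equal size form a \emph{Whitney pair} $(Q,R)$ if their closures are disjoint while the closures of their parents meet. The corresponding sets $Q\times R$ partition $\{x\neq y\}$, and $\ell(Q)\le|x-y|_\infty\le4\ell(Q)$ on $Q\times R$.

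\begin{definition}
A \emph{mass} is a function $\nu:\D\to[0,\infty)$ such that $\nu(Q)$ is at least the sum of the values of $\nu$ on the children of $Q$. If $\nu(Q)>0$, the \emph{level} of $Q$ is the integer $k$ with $2^k\le\nu(Q)<2^{k+1}$. A \emph{$\nu$-layer} $\cL$ is a maximal chain of nested cubes with a common level $k(\cL)$. Its \emph{height} is $h(\cL):=\sup_{Q\in\cL}\ell(Q)\in(0,\infty]$.
\end{definition}

A cube of level $k$ cannot contain two disjoint cubes of level $k$. Hence the layers partition the cubes of positive mass, and two cubes of the same level lie in the same layer if and only if they intersect. A cube lying between two cubes of a layer belongs to that layer.

\begin{definition}\label{def:norm}
Let $\mu,\nu$ be masses, and let $(Q,R)$ be a Whitney pair with $\mu(Q)\nu(R)>0$. Let $\cM$ be the $\mu$-layer of $Q$ and $\cL$ the $\nu$-layer of $R$. We \emph{assign} the pair to $\cM$ if $h(\cM)>h(\cL)$, and to $\cL$ otherwise. For a sequence $\lambda$ indexed by these pairs, put
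\[
 \|\lambda\|_{p,q;\mu,\nu}:=\big\|\{\lambda[\mathcal N]\}_{\mathcal N}\big\|_{\ell^{p,q}},\qquad
 \lambda[\mathcal N]^2:=\sum_{(Q,R)\text{ assigned to }\mathcal N}|\lambda_{QR}|^2,
\]
where $\mathcal N$ runs over the disjoint union of the $\mu$-layers and the $\nu$-layers. With the sequences \eqref{three}, we define
\[
 \|b\|_{\Osc_\kappa^{p,q}(\omega,\sigma)}:=\|t^{11}\|_{p,q;\omega,\sigma}
 +\|t^{21}\|_{p,q;\omega_b,\sigma}+\|t^{12}\|_{p,q;\omega,\sigma_b}.
\]
\end{definition}

That $\omega_b$ and $\sigma_b$ are masses is a case of Lemma~\ref{GS} below.

\subsection{Schatten--Lorentz classes}

A compact operator $T$ belongs to $S^{p,q}$ if its singular values $s_j(T)$ belong to $\ell^{p,q}$, and $S^p:=S^{p,p}$. Let $1<p<\infty$ and $0<q\le\infty$. We use the following standard facts; see \cite{BL,Bhatia}.

\begin{enumerate}[(S1)]
\item By Hardy's inequality, $\|T\|_{S^{p,q}}$ is comparable to the $\ell^{p,q}$ norm of the means $k^{-1}\sum_{j\le k}s_j(T)$. Hence a bound in $S^{p,q}$ passes, up to a constant, to weak operator limits and to block-diagonal parts.
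\item If $1<p_0<p<p_1<\infty$, then $S^{p,q}$ is a real interpolation space between $S^{p_0}$ and $S^{p_1}$. With the same parameters, the same holds for $\ell^{p,q}(\ell^2)$ between $\ell^{p_0}(\ell^2)$ and $\ell^{p_1}(\ell^2)$.
\item For $0<r\le1$, the function $S\mapsto\tr S^r$ is concave and subadditive on positive operators.
\end{enumerate}
We also need the noncommutative Khintchine inequality \cite{LP}: for $2\le p<\infty$ and independent random signs $\varepsilon_i$,
\begin{equation}\label{khintchine}
 \Big(\mathbb E\Big\|\sum_i\varepsilon_iY_i\Big\|_{S^p}\Big)^p\lesssim
 \tr\Big(\sum_iY_i^*Y_i\Big)^{p/2}+\tr\Big(\sum_iY_iY_i^*\Big)^{p/2}.
\end{equation}

\subsection{Singular integral operators}

\begin{definition}\label{def:kernel}
A scalar function $K\in C^{\lfloor n/2\rfloor+1}(\{x\ne y\})$ is a \emph{kernel of order} $\kappa\in\R$ if
\[
 |\partial_x^\gamma K(x,y)|+|\partial_y^\gamma K(x,y)|\lesssim|x-y|^{-\kappa-|\gamma|},
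 \qquad|\gamma|\le\lfloor n/2\rfloor+1.
\]
It is \emph{non-degenerate} if also $|K(x,y)|\gtrsim|x-y|^{-\kappa}$.
\end{definition}

The Hilbert, Cauchy and Beurling kernels are examples. We say that a bounded operator $T:L^2(\sigma;\C^d)\to L^2(\omega;\C^d)$ has a given \emph{kernel off the diagonal} if, for every Whitney pair, $1_QT1_R$ is the integral operator with that kernel restricted to $Q\times R$.

\begin{lemma}\label{unique}
Let $T,T'$ be bounded operators with the same kernel off the diagonal.
\begin{enumerate}[\upshape(a)]
\item If $\omega$ and $\sigma$ are mutually singular, then $T=T'$.
\item If $T=[b,T_0]$, where $T_0$ is a bounded operator and $b$ is a bounded Borel function, then $\|T\|_{S^{p,q}}\lesssim\|T'\|_{S^{p,q}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z=T-T'$. Two cubes of equal size with disjoint closures have ancestors that form a Whitney pair. Covering by small cubes, we get $1_EZ1_{E'}=0$ for disjoint compact sets $E,E'$. By inner regularity this extends to disjoint Borel sets, which proves (a).

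It also shows that $Z=E_kZ$ for all $k$, where $E_kZ:=\sum_{Q\in\D_k}1_QZ1_Q$. Pass to a sequence $k\to\infty$ along which $E_kT_0\to\Omega$ and $E_kT'\to T''$ weakly. Then $1_Q\Omega=\Omega1_Q$ for all $Q\in\D$, and hence $b\Omega=\Omega b$. Thus $E_kT=[b,E_kT_0]\to0$ weakly, so $T=T'-T''$. Now (b) follows from (S1).
\end{proof}

For a function $m(x,y)$ and an integral operator $Y$, let $S_mY$ be obtained by multiplying the kernel of $Y$ by $m$. The next lemma is a form of the H\"ormander--Mikhlin--Schur theorem of Conde-Alonso, Gonz\'alez-P\'erez, Parcet and Tablate.

\begin{lemma}\label{HMS}
Let $m$ be a kernel of order $0$ with compact support in $\{x\neq y\}$. Let $Y:L^2(\sigma;\C^d)\to L^2(\omega;\C^d)$ have finite rank and a compactly supported kernel. Then, for $1<p<\infty$,
\[
 \|S_mY\|_{S^p}\lesssim\|Y\|_{S^p},
\]
where the constant depends on $m$ only through the bounds in Definition~\ref{def:kernel}.
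\end{lemma}

\begin{proof}
By \cite[Theorem A]{CGPT}, the map $S_m$ is bounded on $S^p(L^2(\R^n))$ with such a constant. By \cite[Theorems 1.18 and 1.19]{LdlS}, the same constant bounds $(Y_{ij})\mapsto(m(z_i,z_j)Y_{ij})$ on $S^p$, for any finite set of points $z_i$ and any block matrices $(Y_{ij})$. Apply this to the blocks $1_QY1_{Q'}$ with $Q,Q'\in\D_k$, taking the centres of the cubes as the points. As $k\to\infty$, the resulting operators converge to $S_mY$ in $S^2$, because $m$ is uniformly continuous. The $S^p$ norm is lower semicontinuous under this convergence.
\end{proof}

\subsection{Matrix weights}

Let $f_1,\dots,f_N$ be the columns of $F$. For $Q\in\D$, let $f_{i,Q}$ be the component of $1_Qf_i$ orthogonal in $L^2(\omega;\C^d)$ to $1_Qf_1,\dots,1_Qf_{i-1}$. Put
\[
 \omega_i(Q):=\|f_{i,Q}\|^2,\qquad u^i_Q:=\omega_i(Q)^{-1/2}f_{i,Q}\quad\text{if }\omega_i(Q)>0.
\]
Define $\sigma_j(R)$ and $v^j_R$ in the same way from $G$ and $\sigma$. For a Whitney pair, there are unique coefficients $t^{ij}_{QR}$ such that
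\begin{equation}\label{expansion}
 F(x)\Gamma G(y)^*=\ell(Q)^\kappa\sum_{i,j}t^{ij}_{QR}\,u_Q^i(x)v_R^j(y)^*
 \quad\text{on }Q\times R,
\end{equation}
where the sum is over those $i,j$ with $\omega_i(Q)\sigma_j(R)>0$. We set
\begin{equation}\label{Lambda}
 \Lambda^{p,q}:=\sum_{i,j=1}^N\|t^{ij}\|_{p,q;\omega_i,\sigma_j}.
\end{equation}
In matrix terms, let $\int_QF^*F\,d\omega=F_Q^*F_Q$ be the Cholesky factorisation, with $F_Q$ upper triangular and with a zero row wherever its diagonal vanishes. Define $G_R$ likewise. Then $\omega_i(Q)=(F_Q)_{ii}^2$, $\sigma_j(R)=(G_R)_{jj}^2$ and $t_{QR}=\ell(Q)^{-\kappa}F_Q\Gamma G_R^*$.

\begin{example}\label{ex:comm}
Take $d=1$, $F=(1,b)$, $G=(1,\overline b)$ and $\Gamma=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Then $\omega_1=\omega$, $\omega_2=\omega_b$, $\sigma_1=\sigma$ and $\sigma_2=\sigma_b$. The expansion \eqref{expansion} reads
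\[
 b(x)-b(y)=\big(\langle b\rangle_Q^\omega-\langle b\rangle_R^\sigma\big)
 +\big(b(x)-\langle b\rangle_Q^\omega\big)-\big(b(y)-\langle b\rangle_R^\sigma\big).
\]
So $t^{22}=0$, the other coefficients have the moduli \eqref{three}, and $\Lambda^{p,q}=\|b\|_{\Osc^{p,q}_\kappa(\omega,\sigma)}$.
\end{example}

\subsection{Model spaces}\label{sec:model}

The reproducing kernel of $K_\Theta$ is
\[
 k_z(w)=(1-\overline{\Theta(z)}\Theta(w))\,c_z(w),\qquad c_z(w):=(1-\overline zw)^{-1}.
\]
The Clark measures $\sigma_\pm$ are defined by
\[
 \operatorname{Re}\frac{1\pm\Theta(z)}{1\mp\Theta(z)}=\int_\T\frac{1-|z|^2}{|\zeta-z|^2}\,d\sigma_\pm(\zeta).
\]
The non-tangential limit of $\Theta$ equals $\pm1$ at $\sigma_\pm$-almost every point, so the two measures are mutually singular. By theorems of Clark \cite{Clark} and Poltoratski \cite{Poltoratski}, every $f\in K_\Theta$ has non-tangential limits $\sigma_\pm$-almost everywhere, and taking these limits defines unitary operators $U_\pm:K_\Theta\to L^2(\sigma_\pm)$. Note that $U_\pm k_0$ is a non-zero constant.

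For $f\in K_\Theta$, let $f^\#$ be the $H^2$ function equal to $\Theta\overline f$ on $\T$. The map $f\mapsto f^\#/z$ is an antilinear isometry of $K_\Theta$, and $f^\#\in K_\Theta\oplus\C\Theta$. Moreover,
\begin{equation}\label{sharp}
 f^\#=\pm\overline f\qquad\sigma_\pm\text{-almost everywhere}.
\end{equation}
Indeed, this is immediate for $k_z^\#(w)=w(\Theta(w)-\Theta(z))/(w-z)$, and it extends by density.

Finally, we need Sarason's criterion \cite[Theorem 8.1]{Sarason}. A bounded operator $A$ on $K_\Theta$ is a truncated Toeplitz operator if and only if
\begin{equation}\label{shift}
 \langle A(zf),zf\rangle=\langle Af,f\rangle\qquad\text{whenever }f,zf\in K_\Theta.
\end{equation}

\section{Nearly weakly orthogonal sequences}\label{NWO}

This section contains the estimates behind both halves of Theorem~\ref{matrix}. We first isolate the kind of NWO sequence that an arbitrary matrix weight produces.

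\begin{definition}
Let $\nu$ be a mass. Vectors $v_R$ in a Hilbert space, indexed by the cubes with $\nu(R)>0$, form a \emph{nested sequence of mass $\nu$} if
\[
 \langle v_R,v_{R'}\rangle=\begin{cases}\sqrt{\nu(R')/\nu(R)},&R'\subseteq R,\\0,&R'\cap R=\varnothing.\end{cases}
\]
\end{definition}

\begin{lemma}\label{GS}
For each $i$, the function $\omega_i$ is a mass, and $(u^i_Q)$ is a nested sequence of mass $\omega_i$. The same holds for $\sigma_j$ and $(v_R^j)$.
\end{lemma}

\begin{proof}
Let $Q'\subseteq Q$. The difference $1_{Q'}f_{i,Q}-f_{i,Q'}$ is a linear combination of $1_{Q'}f_1,\dots,1_{Q'}f_{i-1}$, so it is orthogonal to $f_{i,Q'}$. Therefore
\[
 \langle f_{i,Q},f_{i,Q'}\rangle=\omega_i(Q'),\qquad\|1_{Q'}f_{i,Q}\|^2\ge\omega_i(Q').
\]
The identity gives the inner products for nested cubes, and for disjoint cubes the supports are disjoint. Summing the inequality over the children of $Q$ shows that $\omega_i$ is a mass.
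\end{proof}

For $\nu$-layers, write $\cL'\preceq\cL$ if some cube of $\cL'$ is contained in some cube of $\cL$. The Carleson averaging operator of \cite{Hyto,RS} takes the following form on layers:
\[
 \Car\tau(\cL):=\sum_{\cL'\preceq\cL}2^{k(\cL')-k(\cL)}\tau_{\cL'}.
\]

\begin{lemma}\label{Car}
For $1\le r<\infty$ and $\tau\ge0$, we have $\|\Car\tau\|_{\ell^r}\lesssim\|\tau\|_{\ell^r}$.
\end{lemma}

\begin{proof}
Fix $j\ge0$ and consider the terms with $k(\cL')=k(\cL)-j$. For a given $\cL$, choose from each such $\cL'$ a cube contained in a cube of $\cL$. These cubes are disjoint, and any finite number of them lie in one cube of $\cL$. So there are at most $2^{j+1}$ of them. Conversely, a given $\cL'$ occurs for at most one $\cL$, since two cubes that contain cubes of the chain $\cL'$ must intersect. By H\"older's inequality, this part of the operator has norm at most $2^{-j}2^{(j+1)(1-1/r)}\le2\cdot2^{-j/r}$, which is summable in $j$.
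\end{proof}

\begin{proposition}\label{square}
Let $(v_R)$ be a nested sequence of mass $\nu$, and let $a_R\ge0$ be finitely supported. Put $\tau_\cL:=\sum_{R\in\cL}a_R$. Then, for $\frac12<r<\infty$,
\[
 \tr\Big(\sum_Ra_R\,v_R\otimes v_R\Big)^r\lesssim\sum_\cL\tau_\cL^r.
\]
\end{proposition}

\begin{proof}
Call the operator $S$. Its non-zero eigenvalues depend only on the Gram matrix of the vectors $v_R$ with $a_R>0$. For these finitely many cubes, choose intervals $I_R\subset\R$ with $|I_R|=\nu(R)$, nested when the cubes are nested and disjoint when the cubes are disjoint. This can be done from the largest cubes downwards, because $\nu$ is a mass. We may therefore assume that $v_R=|I_R|^{-1/2}1_{I_R}\in L^2(\R)$.

\emph{The case $r\le1$.} By (S3), it suffices to treat a single layer, of level $k$ and with total coefficient $\tau$. We may take $I_R=[0,\nu(R))$, a subinterval of $I:=[0,2^{k+1})$. In $L^2(I)$, let $\Pi_0$ project onto the constants. For $j\ge1$, let $\Pi_j$ project onto the span of the $2^{j-1}$ Haar functions whose supports have length $2^{k+2-j}$.

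The function $v_R$ has a single jump in $I$, and $0\le v_R\le2^{-k/2}$. So at most one Haar function of each generation has a non-zero coefficient, and $\|\Pi_jv_R\|^2\le4\cdot2^{-j}$. Hence $S^{1/2}\Pi_jS^{1/2}$ has rank at most $2^j$ and trace at most $4\cdot2^{-j}\tau$. These operators sum to $S$. By (S3) and H\"older's inequality,
\[
 \tr S^r\le\sum_{j\ge0}2^{j(1-r)}(4\cdot2^{-j}\tau)^r\lesssim\tau^r,
\]
where we used $r>\frac12$.

\emph{The case $r>1$.} For each layer with $\tau_\cL>0$, let $I_\cL$ be the largest of its intervals $I_R$. Each $I_R$ with $R\in\cL$ lies in $I_\cL$ and has at least half its length. Thus $S_\cL:=\sum_{R\in\cL}a_Rv_R\otimes v_R$ satisfies
\[
 \tr S_\cL=\tau_\cL,\qquad
 \langle S_\cL h,h\rangle\le2\tau_\cL|I_\cL|\,\langle|h|\rangle_{I_\cL}^2.
\]
Let $c_1\ge c_2\ge\dots$ be the decreasing rearrangement of $\Car\tau$. Fix $k\ge1$, and let $\mathscr B$ be the set of layers with $\Car\tau(\cL)>c_k$. It has fewer than $k$ elements. For $\cL\notin\mathscr B$ with $\tau_\cL>0$ we have the Carleson condition
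\[
 \sum_{\cL':\,I_{\cL'}\subseteq I_\cL}\tau_{\cL'}|I_{\cL'}|
 \le2|I_\cL|\Car\tau(\cL)\le2c_k|I_\cL|.
\]
Any two of the intervals are nested or disjoint. The Carleson embedding theorem therefore gives
\[
 \sum_{\cL\notin\mathscr B}\langle S_\cL h,h\rangle\le4c_k\|Mh\|_{2}^2\lesssim c_k\|h\|_2^2,
\]
where $M$ is the Hardy--Littlewood maximal operator. We estimate the layers in $\mathscr B$ by their traces. Since $\tau\le\Car\tau$, this yields
\[
 \sum_{j\le k}s_j(S)\lesssim\sum_{\cL\in\mathscr B}\tau_\cL+kc_k\le2\sum_{j\le k}c_j.
\]
This holds for every $k$, so $\tr S^r\lesssim\sum_jc_j^r$ by majorisation. Lemma~\ref{Car} finishes the proof.
\end{proof}

The next lemma explains why a pair is assigned to the taller of its two layers.

\begin{lemma}\label{rows}
Let $\mu,\nu$ be masses and $2\le p<\infty$. With $\cM$ running over the $\mu$-layers and $\cL$ over the $\nu$-layers,
\[
 \sum_\cM\Big(\sum_{(Q,R):\,Q\in\cM}|\lambda_{QR}|^2\Big)^{p/2}
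 +\sum_\cL\Big(\sum_{(Q,R):\,R\in\cL}|\lambda_{QR}|^2\Big)^{p/2}
 \approx\|\lambda\|_{p,p;\mu,\nu}^p.
\]
\end{lemma}

\begin{proof}
The inequality $\gtrsim$ is clear. For the converse, call $\cM$ and $\cL$ \emph{linked} if there is a Whitney pair $(Q,R)\in\cM\times\cL$. We claim that $\cL$ is linked to at most $7^n$ layers $\cM$ with $h(\cM)\ge h(\cL)$.

Suppose that $h(\cL)<\infty$, and let $R_0$ be the largest cube of $\cL$. If $(Q,R)$ links $\cM$ to $\cL$ and $h(\cM)\ge h(\cL)$, then the ancestor of $Q$ with side length $\ell(R_0)$ belongs to $\cM$. Its $|\cdot|_\infty$-distance from $R_0$ is at most $2\ell(R_0)$. There are $7^n$ such cubes, and each lies in at most one $\mu$-layer. If $h(\cL)=\infty$, it suffices to note that there are at most $2^n$ $\mu$-layers of infinite height. Indeed, each contains all large dyadic cubes of one orthant that touch the origin. This proves the claim.

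Let $\lambda(\cM,\cL)$ be the $\ell^2$ norm of $\lambda$ over the pairs in $\cM\times\cL$. By the claim,
\[
 \Big(\sum_{(Q,R):\,R\in\cL}|\lambda_{QR}|^2\Big)^{p/2}\lesssim
 \lambda[\cL]^p+\sum_{\cM:\,h(\cM)>h(\cL)}\lambda(\cM,\cL)^p.
\]
Sum over $\cL$. Since $p\ge2$, for each $\cM$ the sum of $\lambda(\cM,\cL)^p$ over the layers $\cL$ with $h(\cL)<h(\cM)$ is at most $\lambda[\cM]^p$. This bounds the second sum in the lemma. The first is treated in the same way, using the claim with $\mu$ and $\nu$ interchanged.
\end{proof}

For the next two results, let $(u_Q)$ in $L^2(\omega;\C^d)$ and $(v_R)$ in $L^2(\sigma;\C^d)$ be nested sequences of masses $\mu$ and $\nu$, with each vector supported in its cube. Let $J$ be a kernel of order $\beta\in\R$. For a Whitney pair with $\mu(Q)\nu(R)>0$, let $X_{QR}$ be the operator with kernel
\begin{equation}\label{X}
 \ell(Q)^\beta J(x,y)\,u_Q(x)v_R(y)^*.
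\end{equation}

\begin{proposition}\label{synthesis}
For $p\in(1,\infty)$, $q\in(0,\infty]$ and finitely supported $\lambda$,
\[
 \Big\|\sum_{(Q,R)}\lambda_{QR}X_{QR}\Big\|_{S^{p,q}}\lesssim\|\lambda\|_{p,q;\mu,\nu}.
\]
\end{proposition}

\begin{proof}
The assignment of pairs to layers does not depend on $\lambda$, so the right side is an $\ell^{p,q}(\ell^2)$ norm. By (S2), we may assume that $q=p$.

Fix a smooth $\chi$ that equals $1$ on $[-\frac12,\frac12]^n$ and is supported in $[-\frac34,\frac34]^n$. With $c_Q$ the centre of $Q$, put
\[
 m_{QR}(x,y):=\chi\Big(\frac{x-c_Q}{\ell(Q)}\Big)\chi\Big(\frac{y-c_R}{\ell(Q)}\Big)\ell(Q)^\beta J(x,y).
\]
We have $|x-y|\approx\ell(Q)$ on the support of $m_{QR}$, so these supports have bounded overlap. Take independent random signs $\varepsilon_{QR}$ and define, with sums over the support of $\lambda$,
\[
 m_\varepsilon:=\sum\varepsilon_{QR}m_{QR},\qquad
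 Y_\varepsilon:=\sum\varepsilon_{QR}\lambda_{QR}\,u_Q\otimes v_R.
\]
Then $m_\varepsilon$ is a kernel of order $0$, uniformly in the signs and in the support of $\lambda$. By independence, $\sum\lambda_{QR}X_{QR}=\mathbb E\,S_{m_\varepsilon}Y_\varepsilon$. Lemma~\ref{HMS} gives
\[
 \Big\|\sum\lambda_{QR}X_{QR}\Big\|_{S^p}\lesssim\mathbb E\|Y_\varepsilon\|_{S^p}.
\]

If $p\ge2$, then \eqref{khintchine} bounds the $p$th power of the right side by a multiple of
\[
 \tr\Big(\sum|\lambda_{QR}|^2v_R\otimes v_R\Big)^{p/2}
 +\tr\Big(\sum|\lambda_{QR}|^2u_Q\otimes u_Q\Big)^{p/2}.
\]
Proposition~\ref{square} and Lemma~\ref{rows} show that this is $\lesssim\|\lambda\|_{p,p;\mu,\nu}^p$.

Let $1<p<2$. Suppose first that $\lambda$ is supported on pairs assigned to $\nu$-layers. By concavity and Proposition~\ref{square} with $r=p/2>\frac12$,
\[
 \mathbb E\|Y_\varepsilon\|_{S^p}^p\le\tr\big(\mathbb E\,Y_\varepsilon^*Y_\varepsilon\big)^{p/2}
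 =\tr\Big(\sum|\lambda_{QR}|^2v_R\otimes v_R\Big)^{p/2}\lesssim\sum_\cL\lambda[\cL]^p.
\]
If $\lambda$ is supported on pairs assigned to $\mu$-layers, use $Y_\varepsilon Y_\varepsilon^*$ instead. A general $\lambda$ is a sum of two such sequences.
\end{proof}

\begin{corollary}\label{analysis}
For $p\in(1,\infty)$, $q\in(0,\infty]$ and every $T\in S^{p,q}$,
\[
 \big\|\{\tr(TX_{QR}^*)\}\big\|_{p,q;\mu,\nu}\lesssim\|T\|_{S^{p,q}}.
\]
\end{corollary}

\begin{proof}
By Proposition~\ref{synthesis}, each $X_{QR}$ lies in $S^r$ for all $r>1$, so the traces are defined. For finitely supported $\lambda$ and the conjugate exponent $p'$,
\[
 \Big|\sum\overline{\lambda_{QR}}\tr(TX_{QR}^*)\Big|
 \le\|T\|_{S^p}\Big\|\sum\lambda_{QR}X_{QR}\Big\|_{S^{p'}}
 \lesssim\|T\|_{S^p}\|\lambda\|_{p',p';\mu,\nu}.
\]
The duality of $\ell^p(\ell^2)$ and $\ell^{p'}(\ell^2)$ gives the case $q=p$. The general case follows from (S2), applied to the linear map $T\mapsto\{\tr(TX_{QR}^*)\}$.
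\end{proof}

We close the section with the formula announced in the Introduction. Set
\begin{align*}
 C_\mu(Q)&:=\sum_{(Q',R'):\,Q'\subseteq Q}\frac{\mu(Q')}{\mu(Q)}|\lambda_{Q'R'}|^2,\\
 C_\nu(R)&:=\sum_{(Q',R'):\,R'\subseteq R}\frac{\nu(R')}{\nu(R)}|\lambda_{Q'R'}|^2.
\end{align*}

\begin{proposition}\label{closed}
For $2<p<\infty$,
\[
 \|\lambda\|_{p,p;\mu,\nu}^p\approx\sum_{(Q,R)}|\lambda_{QR}|^2\big(C_\mu(Q)+C_\nu(R)\big)^{p/2-1}.
\]
\end{proposition}

\begin{proof}
Let $r=p/2$, $a_R=\sum_Q|\lambda_{QR}|^2$ and $\tau_\cL=\sum_{R\in\cL}a_R$. By Lemma~\ref{rows} and symmetry, it suffices to show that $\sum_Ra_RC_\nu(R)^{r-1}\approx\sum_\cL\tau_\cL^r$. For $R\in\cL$,
\[
 \frac12\sum_{R'\in\cL,\ R'\subseteq R}a_{R'}\le C_\nu(R)\le2\Car\tau(\cL).
\]
The first inequality gives $\sum_{R\in\cL}a_RC_\nu(R)^{r-1}\gtrsim\tau_\cL^r$, by telescoping the $r$th powers of the partial sums along the chain. The second, with H\"older's inequality and Lemma~\ref{Car}, gives the opposite estimate.
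\end{proof}

\section{The lower bound for singular integrals}\label{lower}

We now recover the coefficients $t^{ij}_{QR}$ by testing the operator against \eqref{X}, with a kernel $J$ chosen to cancel $K$.

\begin{proposition}\label{lowerbound}
In the setting of Theorem~\ref{matrix}, let $T\in S^{p,q}$ have the kernel \eqref{fullkernel} off the diagonal. Then $\Lambda^{p,q}\lesssim\|T\|_{S^{p,q}}$.
\end{proposition}

\begin{proof}
Since $K$ is non-degenerate, $J:=K/|K|^2$ is a kernel of order $-\kappa$, and $K\overline J=1$. Fix $i,j$. By Lemma~\ref{GS}, we may form the operators \eqref{X} with this $J$ and with the sequences $(u_Q^i)$ and $(v_R^j)$.

We have $X_{QR}=1_QX_{QR}1_R$, and both $X_{QR}$ and $1_QT1_R$ are Hilbert--Schmidt. So $\tr(TX_{QR}^*)$ is the inner product of their kernels:
\[
 \tr(TX_{QR}^*)=\ell(Q)^{-\kappa}\iint_{Q\times R}u_Q^i(x)^*F(x)\Gamma G(y)^*v_R^j(y)\,d\omega(x)\,d\sigma(y).
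\]
For a fixed cube, the vectors $u_Q^i$ are orthonormal in $i$, and similarly for $v_R^j$. By \eqref{expansion}, the right side therefore equals $t^{ij}_{QR}$. Apply Corollary~\ref{analysis} and sum over $i,j$.
\end{proof}

\begin{remark}
Let $K_1,\dots,K_s$ be kernels of order $\kappa$ with $\sum_l|K_l|\gtrsim|x-y|^{-\kappa}$, and let $T_l$ be corresponding operators. The same proof, with $J_l=K_l/\sum_k|K_k|^2$, gives $\Lambda^{p,q}\lesssim\sum_l\|T_l\|_{S^{p,q}}$. Since the upper bound does not use non-degeneracy, Theorem~\ref{matrix} also holds for the vector of Riesz transforms.
\end{remark}

\section{The upper bound for singular integrals}\label{upper}

Here we build the operator from its Whitney blocks. We then give an example that delimits the result.

\begin{proposition}\label{upperbound}
In the setting of Theorem~\ref{matrix}, suppose that $\Lambda^{p,q}<\infty$. Then there is an operator $T$ with the kernel \eqref{fullkernel} off the diagonal such that $\|T\|_{S^{p,q}}\lesssim\Lambda^{p,q}$.
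\end{proposition}

\begin{proof}
Let $X^{ij}_{QR}$ be the operators \eqref{X} formed with $J=K$ and with the sequences $(u_Q^i)$ and $(v_R^j)$. By \eqref{expansion}, the restriction of \eqref{fullkernel} to $Q\times R$ is the kernel of
\[
 T_{QR}:=\sum_{i,j}t^{ij}_{QR}X^{ij}_{QR}.
\]
Lemma~\ref{GS} and Proposition~\ref{synthesis} show that the sum of $T_{QR}$ over any finite set of Whitney pairs has $S^{p,q}$ norm $\lesssim\Lambda^{p,q}$. Let the finite sets increase to all Whitney pairs, and let $T$ be a weak operator limit point of the sums. The sets $Q\times R$ are disjoint, so $1_QT1_R=T_{QR}$ for every pair. The norm bound follows from (S1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{matrix}]
Combine Propositions~\ref{lowerbound} and~\ref{upperbound}.
\end{proof}

\begin{example}\label{ex:sharp}
Let $n=\kappa=1$ and $K(x,y)=1/(x-y)$. For an integer $m\ge2$ and $\theta>5$, put $x_k=\theta^{-2k}$, $y_k=\theta^{-2k-1}$, and
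\[
 \omega=\frac1m\sum_{k=1}^{m-1}x_k^2\delta_{x_k},\qquad
 \sigma=\delta_0+\frac1m\sum_{k=1}^{m-1}\delta_{y_k}.
\]
Let $b=1$ on the support of $\omega$ and $b=0$ on that of $\sigma$, so that $t^{21}=t^{12}=0$.

The pairs with $0\in R$ are all assigned to one $\sigma$-layer, of level $0$ and infinite height. They give $m-1$ entries of size $\approx m^{-1/2}$. In any other pair with $t^{11}_{QR}\ne0$, the interval $R$ contains a single $y_j$, with $\ell(R)\approx y_j$ and $\omega(Q)\lesssim y_j^2/m$. These pairs give $O(m)$ entries of size $O(1/m)$. Hence $\|b\|_{\Osc_1^{1,1}(\omega,\sigma)}\lesssim1$, uniformly in $m$ and $\theta$.

On the other hand, the commutator has a submatrix with entries $m^{-1}x_k/(x_k-y_j)$. As $\theta\to\infty$, it tends to the triangular matrix $(m^{-1}1_{j\ge k})$, whose trace norm is $\approx\log m$. So Corollary~\ref{cor:comm} fails for $p=q=1$.

If instead $\sigma=\delta_0$, the commutator has rank one and norm $\approx1$, while $\|t^{11}\|_{\ell^p}\approx m^{1/p-1/2}$. So the plain $\ell^p$ norm of the coefficients is the wrong quantity for every $p\neq2$.
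\end{example}

\section{Truncated Toeplitz operators}\label{TTO}

It remains to identify a truncated Toeplitz operator with a commutator. We use $\sigma_-$ on the domain and $\sigma_+$ on the range, so that the kernel off the diagonal determines the operator. Throughout, $\zeta$ is the variable of $\sigma_+$ and $\eta$ that of $\sigma_-$.

\begin{lemma}\label{clarkkernel}
Let $\phi,\psi,b$ be as in Theorem~\ref{main}, and suppose that $A=A_{\phi+\overline\psi}$ is bounded. Then $U_+AU_-^*$ has the kernel
\begin{equation}\label{loewner}
 \frac{b(\zeta)-b(\eta)}{1-\zeta\overline\eta}=-\eta\,\frac{b(\zeta)-b(\eta)}{\zeta-\eta}
\end{equation}
off the diagonal.
\end{lemma}

\begin{proof}
Let $P_+$ be the projection onto $H^2$. We have $P_\Theta=P_+-\Theta P_+\overline\Theta$, and $P_+(\overline hc_z)=\overline{h(z)}c_z$ for $h\in H^2$. These identities give
\[
 P_\Theta(\overline\phi k_z)=\big(\overline{\phi(z)}-\overline{\Theta(z)}\phi^\#\big)c_z,\qquad
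 P_\Theta(\psi k_z)=\big(\psi-\overline{\psi^\#(z)}\,\Theta\big)c_z.
\]
The sum of these two functions is $A^*k_z$. At $\sigma_-$-almost every point, $\Theta=-1$ and $\phi^\#=-\overline\phi$ by \eqref{sharp}. Hence, for $g\in L^2(\sigma_-)$ and $f=U_-^*g$,
\[
 Af(z)=\langle g,U_-A^*k_z\rangle
 =\int\frac{\phi(z)+\psi^\#(z)+\Theta(z)\phi(\eta)+\overline{\psi(\eta)}}{1-z\overline\eta}\,g(\eta)\,d\sigma_-(\eta).
\]
Let $(Q,R)$ be a Whitney pair, let $g$ be supported in $R$, and let $z\to\zeta\in Q\cap\T$ non-tangentially. The denominator stays away from zero. For $\sigma_+$-almost every $\zeta$ we have $\Theta(z)\to1$ and, by \eqref{sharp}, $\phi(z)+\psi^\#(z)\to b(\zeta)$. So the numerator tends to $b(\zeta)-b(\eta)$ in $L^2(\sigma_-)$, which proves the lemma.
\end{proof}

The converse removes the assumption that $A$ is bounded.

\begin{lemma}\label{bounded}
If some bounded $Y:L^2(\sigma_-)\to L^2(\sigma_+)$ has the kernel \eqref{loewner} off the diagonal, then $A_{\phi+\overline\psi}$ is bounded.
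\end{lemma}

\begin{proof}
By Lemma~\ref{unique}(a),
\[
 Y-\zeta Y\overline\eta=b\otimes1-1\otimes\overline b,
\]
since both sides have the kernel $b(\zeta)-b(\eta)$ off the diagonal. Put $A':=U_+^*YU_-$, and suppose that $f,zf\in K_\Theta$. As $zf\perp k_0$, both functions $U_\pm(zf)$ are orthogonal to the constants. Therefore
\[
 \langle A'(zf),zf\rangle-\langle A'f,f\rangle
 =\big\langle(Y-\zeta Y\overline\eta)U_-(zf),U_+(zf)\big\rangle=0.
\]
By \eqref{shift}, $A'=A_{\phi'+\overline{\psi'}}$ for some $\phi',\psi'\in K_\Theta$. Let $b'$ be the corresponding boundary function. Lemma~\ref{clarkkernel} shows that $b'(\zeta)-b'(\eta)=b(\zeta)-b(\eta)$ almost everywhere. So $b'-b$ is constant.

Let $\phi_0=\phi'-\phi$ and $\psi_0=\psi'-\psi$, and write $\psi_0^\#=h+a\Theta$ with $h\in K_\Theta$ and $a\in\C$. By \eqref{sharp},
\[
 b'-b=h\pm\phi_0\pm a\qquad\sigma_\pm\text{-almost everywhere}.
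\]
Thus $U_\pm(h\pm\phi_0)$ is constant for both signs, and $h,\phi_0\in\C k_0$. It follows that $\psi_0^\#$, and hence $\psi_0$, is a linear combination of $1$ and $\Theta$. Since $P_\Theta1=k_0$ and $P_\Theta\Theta=0$, this gives $\psi_0\in\C k_0$. Finally, $A_{k_0}=A_{\overline{k_0}}=I$. So $A_{\phi+\overline\psi}$ differs from the bounded operator $A'$ by a multiple of the identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The Cauchy kernel $1/(\zeta-\eta)$ is a non-degenerate kernel of order $1$ on $\R^2$, and $b\in L^2(\sigma_++\sigma_-)$. Multiplication by $-\eta$ is unitary on $L^2(\sigma_-)$, so Corollary~\ref{cor:comm}(i) applies to the kernel \eqref{loewner}. Its constants depend only on $p$ and $q$.

If $A=A_{\phi+\overline\psi}\in S^{p,q}$, then Lemma~\ref{clarkkernel} and the corollary give
\[
 \|b\|_{\Osc_1^{p,q}(\sigma_+,\sigma_-)}\lesssim\|A\|_{S^{p,q}}.
\]
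Conversely, suppose that the oscillation norm is finite. The corollary provides an operator $Y$ with the kernel \eqref{loewner} off the diagonal and with $\|Y\|_{S^{p,q}}\lesssim\|b\|_{\Osc_1^{p,q}(\sigma_+,\sigma_-)}$. By Lemma~\ref{bounded}, $A$ is bounded. By Lemmas~\ref{clarkkernel} and~\ref{unique}(a), $U_+AU_-^*=Y$. Hence $\|A\|_{S^{p,q}}=\|Y\|_{S^{p,q}}$, and the proof is complete.
\end{proof}

\section{Declarations}

\subsection*{Use of AI} This paper, including its results and proofs, was produced by an AI system.

\subsection*{Data} No data were generated or used.

\end{document}
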